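\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tS}{\widetilde{\Sigma}}

\title{Generic fibres of word maps in large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
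Let $w$ be a nontrivial word of length $L$ that is not a proper power. Using representations modelled on the Cayley graph of the one-relator group of $w$, we show that its word map has geometrically irreducible generic fibre on every simply connected simple algebraic group of rank at least $8L^5$, in every characteristic. Consequently, a nontrivial word is almost uniform on the finite simple groups of Lie type of each sufficiently large fixed rank if and only if it is not a proper power.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper carries out three tasks:
\begin{enumerate}
\item[(a)] Give a criterion, in terms of one-parameter families of representations of a free group, for a word map to have geometrically irreducible generic fibre.
\item[(b)] For any word that is not a proper power, construct such families in every classical group of large rank.
\item[(c)] Deduce that the generic fibre of such a word is geometrically irreducible in large rank, and that its values equidistribute in the corresponding finite groups.
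\end{enumerate}

Let $F$ be a free group of rank $r$, and let $1\neq w\in F$. Substitution defines a word map $w:G^r\to G$ for every group $G$. When $G$ is a semisimple algebraic group, this map is dominant by a theorem of Borel \cite{Bor83}. The next question is whether the equation $w=g$ defines an irreducible variety for general $g$. Its finite counterpart is Shalev's problem of deciding which words are \emph{almost uniform}, meaning that the distribution of their values on a large finite simple group is close to uniform in the $L^1$-norm (see \cite{Sha13, BGK14}). For groups of Lie type of bounded rank, the two questions are linked by the Lang--Weil estimate (see \cite{LST19}). Proper powers fail both tests. We show that, once the rank is large in terms of the word, no other word fails.

We begin with (a). Let $T\subset G$ be a maximal torus, with Weyl group $W$. The components of the fibres $w^{-1}(t)$ form a finite cover of $T$, which we must show to be trivial. Suppose that, starting from a representation $\rho:F\to G$ for which $\rho(w)$ has general eigenvalues, we can move $\rho$ so that these eigenvalues travel along a one-parameter subgroup of $T$. Then this subgroup lifts to the cover, and so do its $W$-conjugates. The cover is therefore an isogeny, and it can be computed from representations over a field of Laurent series. The precise statement is Proposition \ref{criterion}.

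If $w\notin[F,F]$, diagonal representations provide such a motion. For $w\in[F,F]$ they do not, and (b) supplies a substitute. We take the $2$-cells around an edge in the Cayley complex of $F/\langle\!\langle w\rangle\!\rangle$, and consider the representations that are monomial along the boundaries of these cells. Each cell contributes an eigenvalue of $\rho(w)$. Rescaling the central edge rescales some of these eigenvalues and leaves every other eigenvalue unchanged.

Task (c) is our main result. Here $L$ is the length of the cyclic reduction of $w$.

\begin{thm}[=Theorems \ref{main}, \ref{finite}]\label{intro}
Suppose that $w\neq1$ is not a proper power, and let $\ell\geq 8L^5$.
\begin{enumerate}
\item For every simply connected simple algebraic group $G$ of rank $\ell$ over an algebraically closed field, the generic fibre of $w:G^r\to G$ is geometrically irreducible.
\item For every such group defined over $\bF_q$, the distribution of the values of $w$ on $G(\bF_q)$ is at $L^1$-distance $O_{w,\ell}(q^{-1/2})$ from the uniform distribution. The same holds for the simple quotient of $G(\bF_q)$.
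\end{enumerate}
\end{thm}

The main step of the proof is a relative version of Borel's theorem (Proposition \ref{dominance}): the constraints imposed in (b) do not prevent $\rho(w)$ from having general eigenvalues. To prove it, we extend the graph to a monomial representation and couple this to an auxiliary one. The resulting second-order variation of $\rho(w)$ has a pole when the two representations acquire a common eigenvalue. We compute the polar part by Fox calculus, and find that the variation reaches every direction.

Almost uniformity was previously established for special classes of words. Garion and Shalev \cite{GS09} proved it for the commutator. Larsen, Shalev and Tiep \cite{LST19} proved it, together with irreducibility of the generic fibre, for products of two nontrivial words in disjoint sets of variables. For $\SL_2$, Bandman and Kunyavski\u{\i} \cite{BK13} gave a criterion in terms of the trace polynomial. For noncommutative polynomials, Vol\v{c}i\v{c} \cite{Vol20} determined when prescribing a single eigenvalue gives an irreducible hypersurface in large size, whereas we prescribe all the eigenvalues. To our knowledge, Theorem \ref{intro} is the first result of this kind for all words that are not proper powers. It does not cover ranks below $8L^5$. Unlike \cite{GS09, LST19}, it also does not cover alternating groups, or groups of growing rank over a fixed field.

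\section{Some calculus for word maps}

We work over an algebraically closed field $k$ of arbitrary characteristic. Varieties are reduced, and a property holds at a \emph{general} point if it holds on a dense open set. For a dominant morphism $X\to Y$ of irreducible varieties, the following are equivalent \cite[4.5.9, 9.7.7]{EGA}: the general fibre is irreducible; the generic fibre is geometrically irreducible; $k(Y)$ is separably closed in $k(X)$.

Let $G$ be a simply connected semisimple group, with maximal torus $T$ and Weyl group $W$. We identify $G^r$ with $\Hom(F,G)$, so that the word map is $\rho\mapsto\rho(w)$. Write $\pi:T\to T/W$ and $\chi:G\to T/W$ for the quotient maps, and $T^\circ\subset T$ for the complement of the kernels of the roots. The group $W$ acts freely on $T^\circ$. For $t\in T^\circ$, the fibre $\chi^{-1}(\pi(t))$ is the conjugacy class of $t$, which is isomorphic to $G/T$ (see \cite{Ste65, Ste68}). We write $e^\lambda\in k[T]$ for the function given by $\lambda\in X^*(T)$.

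We will repeatedly use the following

\begin{thm}[Borel \cite{Bor83}]\label{borel}
If $w\neq1$, then $w:G^r\to G$ is dominant.
\end{thm}

For $G$ simple of classical type and rank $\ell$, put $n=\ell+1$ in type $A$, and $n=\ell$ otherwise. We use the usual coordinates $\theta_1,\dots,\theta_n$, in which each root has the form $\pm\theta_i\pm\theta_j$, $\pm\theta_i$ or $\pm2\theta_i$. Let $\delta_i\in X_*(T)\otimes\bQ$ be the element whose pairing with a root is the coefficient of $\theta_i$ in that root. Thus $\delta_i-\delta_j$ is a coroot for $i\neq j$.

In types $B$, $C$, $D$ with $\ell\geq5$, we will use two derived groups of standard Levi subgroups:
\begin{equation}\label{levis}
H'=\SL_n,\qquad H''=\SL_m\times K.
\end{equation}
Here $m=n-1$ and $K=\SL_2$ in types $B$ and $C$, while $m=n-2$ and $K=\SL_2\times\SL_2$ in type $D$. Their maximal tori have codimension one in $T$, and are annihilated by $\theta_1+\dots+\theta_n$ and $\theta_1+\dots+\theta_m$ respectively. Hence these two tori are not $W$-conjugate. Both meet $T^\circ$, because $m\geq3$.

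\subsection{The product formula}

Suppose that $w=x_1^{\eps_1}\cdots x_L^{\eps_L}$ is cyclically reduced, where each $x_i$ is a free generator and $\eps_i=\pm1$. Let $p_j$ be the prefix of $w$ of length $j$, and put
\[
n_i=\begin{cases} i&\text{if }\eps_i=1,\\ i-1&\text{if }\eps_i=-1,\end{cases}
\qquad\qquad g_i=p_{n_i}.
\]
Since $w$ is cyclically reduced, we have
\begin{equation}\label{distinct}
n_i\not\equiv n_j \pmod L\qquad\text{whenever } i\neq j \text{ and } x_i=x_j.
\end{equation}

The following is the multiplicative form of the Fox derivative \cite{Fox53}.

\begin{lem}\label{fox}
If $\rho'(x)=\rho(x)h_x$ for each generator $x$, then
\[
\rho'(w)=\Bigl(\,\prod_{i=1}^L\rho(g_i)\,h_{x_i}^{\eps_i}\,\rho(g_i)^{-1}\Bigr)\rho(w).
\]
\end{lem}

\begin{proof}
For either value of $\eps_i$, we have
\[
\rho(p_{i-1})\,\rho'(x_i)^{\eps_i}=\rho(g_i)\,h_{x_i}^{\eps_i}\,\rho(g_i)^{-1}\rho(p_i).
\]
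Apply this for $i=1,\dots,L$ in turn.
\end{proof}

Suppose that $F$ acts on a set $Y$. We regard a pair $(y,x)$, with $y\in Y$ and $x$ a generator, as an edge from $y$ to $xy$. Applying the letters of $w$ from right to left gives a path from $w^{-1}y$ to $y$, called the \emph{$w$-path ending at $y$}. It runs through the edges $(g_i^{-1}y,x_i)$, and defines the $1$-chain
\[
c(y)=\sum_{i=1}^L\eps_i\,(g_i^{-1}y,x_i).
\]
If $Y$ is finite, a choice of weights $\tau(y,x)\in k^\times$ gives a \emph{monomial representation} $\beta(x)e_y=\tau(y,x)e_{xy}$. It satisfies
\begin{equation}\label{holonomy}
\beta(w)\,e_{w^{-1}y}=\tau^{c(y)}e_y,
\end{equation}
where $\tau^c$ is the monomial in the weights with exponent vector $c$.

\subsection{The eigenvalue cover}

\begin{defn}
The \emph{eigenvalue cover} of $w\neq1$ on $G$ is
\[
\tX_G=\{(\rho,t)\in G^r\times T^\circ \,:\, \chi(\rho(w))=\pi(t)\}.
\]
\end{defn}

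By Theorem \ref{borel}, it is a $W$-torsor over a dense open subset of $G^r$, and it dominates $T$. In particular it is smooth, and $W$ permutes its components transitively. It depends only on the conjugacy class of $w$.

\begin{lem}\label{reduction}
If the general fibre of $\tX_G\to T$ is irreducible, then so is the general fibre of $w:G^r\to G$.
\end{lem}

\begin{proof}
The fibre $X_t$ over $t\in T^\circ$ consists of those $\rho$ for which $\rho(w)$ is conjugate to $t$. The conjugation map $G\times w^{-1}(t)\to X_t$ is the pullback of $G\to G/T$, and hence is a $T$-torsor. So $w^{-1}(t)$ is irreducible whenever $X_t$ is. Finally, the conjugates of a dense open subset of $T$ contain a dense open subset of $G$.
\end{proof}

\begin{lem}\label{monodromy}
Suppose that $G$ is simple of type $A$, or of type $B$, $C$ or $D$ with $\ell\geq5$. Then $\tX_G$ is irreducible.
\end{lem}

\begin{proof}
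Let $W'\subset W$ be the stabilizer of a component. We must show that $W'=W$. Let $H$ be the derived group of a standard Levi subgroup, and suppose that its maximal torus meets $T^\circ$ and that $\tX_H$ is irreducible. Then a dense open subset of $\tX_H$ maps to $\tX_G$, equivariantly for the Weyl group $W_H$. Hence $W'$ contains a conjugate of $W_H$.

Let $G=\SL_n$. If $W'$ fixed an index, the corresponding eigenvalue of $\rho(w)$ would be a rational function on $G^r$. This function and its inverse are integral over $k[G^r]$, so it would be a unit of that ring, and therefore constant. This contradicts Theorem \ref{borel}. The case $n=2$ follows. For $n\geq3$, induction shows that $W'$ contains a conjugate of $S_{n-1}$. Since it fixes no index, it is $S_n$.

In the other types, the groups \eqref{levis} are products of special linear groups, so the first paragraph applies to them. Using $H'$, we may choose the component so that $S_n\subset W'$. Using $H''$, we see that $W'$ contains a change of exactly one sign in types $B$ and $C$, and of exactly two signs in type $D$. Together with $S_n$, such an element generates $W$.
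\end{proof}

\subsection{A criterion for irreducibility}

A point $t\in T(k((z)))$ has a valuation ${\rm val}(t)\in X_*(T)$, defined by $\langle\lambda,{\rm val}(t)\rangle={\rm ord}_z\,e^\lambda(t)$. Let $\cN\subset X_*(T)$ be the subgroup generated by the elements ${\rm val}(t)$ for $(\rho,t)\in\tX_G(k((z)))$. It is stable under $W$.

\begin{prop}\label{criterion}
Suppose that $G$ is simple and $\tX_G$ is irreducible. Let $\Sigma\subset G^r$ be an irreducible closed subvariety with a $\Gm$-action $\rho\mapsto\rho_s$, and let $0\neq\nu\in X_*(T)$. Assume that:
\begin{enumerate}
\item $\rho_s(w)=\nu(s)\rho(w)=\rho(w)\nu(s)$ for all $\rho\in\Sigma$ and $s\in k^\times$;
\item the map $\Sigma\to T/W$, $\rho\mapsto\chi(\rho(w))$, is dominant.
\end{enumerate}
Then $\nu\in\cN$. If moreover $\cN=X_*(T)$, then the general fibre of $\tX_G\to T$ is irreducible.
\end{prop}

\begin{proof}
Let $M$ be the centralizer of $\nu$ in $G$. By (1), we have $\rho(w)\in M$ for $\rho\in\Sigma$. This gives a map $\Sigma\to T/W_M$, which is equivariant when $\Gm$ acts on the target by translation through $\nu$. It is dominant by (2). Let $\tS$ be the normalization of a component of $\Sigma\times_{T/W_M}T$ that dominates $T$. Then $\Gm$ acts on the affine variety $\tS$, the map $\tS\to T$ is equivariant, and the part of $\tS$ over $T^\circ$ maps to $\tX_G$. Acting by $z\in k((z))^\times$ on a $k$-point of this part shows that $\nu\in\cN$.

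Let $\mathcal E$ be the separable closure of $k(T)$ in $k(\tX_G)$, and let $R$ be the integral closure of $k[T]$ in $\mathcal E$. Assuming that $\cN=X_*(T)$, we will prove that $R=k[T]$.

Since $\tX_G$ is normal, the elements of $R$ are regular on it, and can be pulled back to $k(\tS)$. This pullback is injective on $k[T]$. It is therefore injective on $R$, which is a domain integral over $k[T]$. We thus regard $\mathcal E$ as a subfield of $k(\tS)$, and then $R\subset k[\tS]$ by normality.

Only finitely many subfields of $k(\tS)$ are separable algebraic extensions of $k(T)$. They are permuted by $k^\times$, which is divisible and so preserves each of them. Hence $R$ is a $\Gm$-stable subalgebra of $k[\tS]$. In this way we obtain a rational $\Gm$-action on $R$ that extends translation through $\nu$.

The group $W$ acts on $R$ through its action on $\tX_G$. By conjugation we obtain, for each $\sigma\in W$, a rational $\Gm$-action $\gamma_\sigma$ on $R$ that extends translation through $\sigma\nu$. These actions commute. Indeed, the finite group $\Delta={\rm Aut}(\mathcal E/k(T))$ is normalized by each $\gamma_\sigma(k^\times)$, and so is centralized by it, again by divisibility. The commutator of $\gamma_\sigma(s)$ and $\gamma_{\sigma'}(s')$ lies in $\Delta$. It is therefore multiplicative in $s$, and hence trivial.

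Thus $R$ is graded by $\bZ^W$, with $\deg e^\lambda=(\langle\lambda,\sigma\nu\rangle)_{\sigma\in W}$. Since $G$ is simple, the orbit $W\nu$ spans $X_*(T)\otimes\bQ$. So distinct characters have distinct degrees.

A nonzero homogeneous element $\phi\in R$ satisfies a monic homogeneous equation over $k[T]$. If $\deg\phi=0$, the coefficients of this equation are constant, and so is $\phi$. In general, some coefficient other than the leading one is nonzero, so that $a\deg\phi=\deg e^\lambda$ for some $a\geq1$ and $\lambda\in X^*(T)$. Then $\phi^ae^{-\lambda}$ is a nonzero constant. Evaluating at the points of $\tX_G(k((z)))$, we find that $a$ divides $\langle\lambda,\nu'\rangle$ for every $\nu'\in\cN=X_*(T)$. Hence $\lambda=a\lambda'$ for some $\lambda'\in X^*(T)$, and $\phi\in k\,e^{\lambda'}$. This proves that $R=k[T]$, so that $\mathcal E=k(T)$.
\end{proof}

\section{Spaces of representations attached to a Cayley graph}

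In this section, $w$ is cyclically reduced of length $L\geq2$ and is not a proper power. We construct a variety $\Sigma$ as in Proposition \ref{criterion}.

As an example, take $w=aba^{-1}b^{-1}$. The Cayley graph of the one-relator group is the square grid. Consider two unit squares with a common $a$-edge, and label six basis vectors of $k^N$ by their vertices. We require $\rho(a)$ and $\rho(b)$ to act monomially along the seven edges, on these vectors and on the dual covectors. The remaining matrix entries are unconstrained.

Each square gives an eigenvector of $\rho(w)$, whose eigenvalue is a monomial in the seven weights. If we multiply the weight of the common edge by $s$, these two eigenvalues are multiplied by $s$ and $s^{-1}$. The rest of $\rho(w)$ does not change, because every $w$-path through that edge is one of the two squares.

Section \ref{sec_family} gives this construction for any $w$. Sections \ref{sec_coupling} and \ref{sec_dominance} show that the other eigenvalues remain free.

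\subsection{The star of an edge}\label{sec_family}

Let $F$ act by left multiplication on $\Gamma=F/\langle\!\langle w\rangle\!\rangle$. Every $w$-path in $\Gamma$ is closed. We recall two classical facts about one-relator groups:

\begin{thm}\label{onerelator}
\begin{enumerate}
\item (Lyndon \cite{Lyn50}) The chains $c(\gamma)$, $\gamma\in\Gamma$, are linearly independent over $\bZ$.
\item (Weinbaum \cite{Wei72}) The prefixes $p_0,\dots,p_{L-1}$ have distinct images in $\Gamma$.
\end{enumerate}
\end{thm}

Statement (1) is the freeness of the relation module, and requires that $w$ not be a proper power.

Fix a generator $a$ that occurs in $w$, and put $I=\{i:x_i=a\}$. Then $|I|\leq L-1$. The $w$-paths through the edge $(1,a)$ are those ending at the vertices $g_i$, $i\in I$. These vertices are distinct, by \eqref{distinct} and Theorem \ref{onerelator}(2). Let $\Theta^+$ and $\Theta^-$ be two copies of the union of these paths, and let $\Theta=\Theta^+\sqcup\Theta^-$. We denote the two copies of a vertex $\gamma$ by $\gamma^\pm$.

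Let $\cY$ consist of the vertices of $\Theta$ and one more point $*$. Its cardinality satisfies
\begin{equation}\label{size}
d:=|\cY|\leq 2\bigl(1+(L-1)^2\bigr)+1\leq 2L^2-3.
\end{equation}
For each generator $x$, let $D_x\subset\cY$ be the set of sources of the $x$-edges of $\Theta$. These edges define an injection $D_x\to\cY$. As in the method of M.~Hall \cite{Hal49} (see also \cite{Sta83}), we extend it to a permutation of $\cY$ that fixes $*$. This gives an action of $F$ on $\cY$.

\begin{defn}
A point $y\in\cY$ is \emph{marked} if the $w$-path ending at $y$ lies in $\Theta$, that is, if $g_i^{-1}y\in D_{x_i}$ for all $i$.
\end{defn}

Such a path lies in one copy of the Cayley graph. Hence $wy=y$ for every marked $y$. By Theorem \ref{onerelator}(1), the chains $c(y)$ of the marked points are linearly independent. The points $g_i^\pm$, $i\in I$, are marked, and $*$ is not.

Now let $G$ be simply connected and simple of classical type, with $n\geq d+2$. Identify $\cY$ with $\{1,\dots,d\}$. For each generator $x$, choose a monomial matrix $\dot x\in\SL_d\subset G$ whose underlying permutation is that of $x$. Let $M_x$ be the Levi subgroup of $G$ that centralizes $\delta_y$ for all $y\in D_x$. Define
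\[
\Sigma_G=\{\rho\in G^r\,:\,\rho(x)\in\dot xM_x\text{ for every generator }x\}.
\]
This variety is irreducible, since each $M_x$ is connected. It carries a $\Gm$-action, given by
\[
\rho_s(a)=\rho(a)\cdot(\delta_{1^+}-\delta_{1^-})(s),\qquad\rho_s(x)=\rho(x)\quad\text{for }x\neq a.
\]

\begin{prop}\label{scaling}
Condition (1) of Proposition \ref{criterion} holds for $\Sigma_G$ and
\[
\nu=\sum_{i\in I}\eps_i\,\bigl(\delta_{g_i^+}-\delta_{g_i^-}\bigr).
\]
\end{prop}

\begin{proof}
Let $\rho\in\Sigma_G$. If $(y,x)$ is an edge of $\Theta$, then $\rho(x)$ conjugates $\delta_y$ to $\delta_{xy}$. (Statements about rational cocharacters are understood after clearing denominators.) The same then holds along any path in $\Theta$.

For $i\in I$, the path from $1^\pm$ to $g_i^\pm$ given by the word $g_i$ is a final segment of the $w$-path ending at $g_i^\pm$. So $\rho(g_i)$ conjugates $\delta_{1^\pm}$ to $\delta_{g_i^\pm}$, and Lemma \ref{fox} gives $\rho_s(w)=\nu(s)\rho(w)$. Likewise, $\rho(w)$ centralizes $\delta_y$ for every marked $y$. Hence it commutes with $\nu(s)$.
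\end{proof}

For $G=\SL_N$, the variety $\Sigma_G$ has a simple description. For each edge $(y,x)$ of $\Theta$, column $y$ and row $xy$ of $\rho(x)$ must vanish outside their common entry. We call this entry the weight $\tau(y,x)$. For arbitrary nonzero weights $\tau$ on the edges of $\Theta$, let $\Sigma_\tau\subset\Sigma_{\SL_N}$ be the subvariety with these weights. It is isomorphic to $\prod_x\SL_{N-|D_x|}$, and so is smooth and irreducible. For $\rho\in\Sigma_\tau$ we have
\begin{equation}\label{splitting}
\rho(w)={\rm diag}\bigl(\tau^{c(y)}\bigr)_{y\text{ marked}}\,\oplus\,\rho(w)',
\end{equation}
where $\rho(w)'$ acts on the span of the remaining basis vectors.

\subsection{Coupling and poles}\label{sec_coupling}

Fix weights $\tau$ on $\Theta$. Extend them to a monomial representation $\beta:F\to\SL(B)$ on $B=k^{\cY}$, using the weights at $*$ to correct the determinants. Let $B_0\subset B$ be the span of the unmarked basis vectors, and put
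\[
b=\dim B_0,\qquad C=\beta(w)|_{B_0}.
\]
For a generator $x$, let $B^x$ be the span of the $e_y$ with $y\notin D_x$. By the definition of a marked point,
\begin{equation}\label{span}
\sum_{i=1}^L\beta(g_i)B^{x_i}=B_0.
\end{equation}
Since $\beta$ is monomial, the same formula holds for the dual basis.

Let $\alpha:F\to\GL(U)$ be a finite dimensional representation, and write $D=\alpha(w)$. We call $\alpha$ \emph{nonresonant} if $C$ and $D$ have no common eigenvalue. A \emph{coupling} $(u,v)$ consists of linear maps $u_x:U\to B^x$ and $v_x:B\to U$, one pair for each generator, such that $v_x(e_y)=0$ for $y\in D_x$. Regarding them as endomorphisms of $B\oplus U$ of square zero, we define
\begin{equation}\label{coupled}
\rho_{\alpha,u,v}(x)=\bigl(\beta(x)\oplus\alpha(x)\bigr)(1+u_x)(1+v_x).
\end{equation}
If $\alpha$ takes values in $\SL(U)$, this is a point of $\Sigma_\tau$ for $N=d+\dim U$.

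We now expand $\rho_{\alpha,u,v}(w)$ to first order in $v$. Put
\[
u_i=\beta(g_i)\,u_{x_i}\,\alpha(g_i)^{-1},\qquad v_i=\alpha(g_i)\,v_{x_i}\,\beta(g_i)^{-1},
\]
and let $E=\sum_i\eps_iu_i$ and $E'=\sum_i\eps_iv_i$. The maps $u_i$ take values in $B_0$, and the maps $v_i$ kill the marked basis vectors. By Lemma \ref{fox}, the restriction of $\rho_{\alpha,u,v}(w)$ to $B_0\oplus U$ is
\[
\begin{pmatrix}(1+A)C+O(v^2)&ED+O(v)\\ E'C+O(v^2)&D+O(v)\end{pmatrix}.
\]
Here $A=\sum_{i,j}a_{ij}u_iv_j$, for integers $a_{ij}$ that depend only on $w$.

For $v=0$, the subspace $B_0$ is invariant. Suppose that $\alpha$ is nonresonant. Then, to first order in $v$, this subspace deforms uniquely to an invariant subspace. It is the graph of the unique map $X:B_0\to U$ that satisfies
\begin{equation}\label{sylvester}
XC-DX=E'C.
\end{equation}
If we identify the graph with $B_0$ by projection, the induced operator is $C+Q+O(v^2)$, where
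\begin{equation}\label{Qdef}
Q=Q(\alpha,u,v)=AC+EDX\,\in\,\End(B_0).
\end{equation}
The function $Q$ is bilinear in $(u,v)$ and regular on the open set of nonresonant $\alpha$. It is additive under direct sums of triples $(\alpha,u,v)$.

To study its poles, we need representations with exactly one resonance.

\begin{lem}\label{test}
Let $\mu$ be an eigenvalue of $C$. There is a representation $\alpha_0:F\to\GL_{2L}$ with the following properties:
\begin{enumerate}
\item $\mu$ is an algebraically simple eigenvalue of $\alpha_0(w)$, and no other eigenvalue of $\alpha_0(w)$ is an eigenvalue of $C$.
\item Let $f$ and $\varphi$ be a right and a left eigenvector for $\mu$. For each generator $x$, the vectors $\alpha_0(g_i)^{-1}f$ with $x_i=x$ are linearly independent, and so are the covectors $\varphi\,\alpha_0(g_i)$ with $x_i=x$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $w$ is cyclically reduced, the rules $x_i^{\eps_i}\cdot i=i-1$ define partial injections of $\bZ/L$. Extend them to an action of $F$. The $w$-path ending at $0$ is a closed loop through $L$ distinct vertices and $L$ distinct edges, and $g_i^{-1}\cdot0=n_i$.

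For an orbit $O$ of $w$ on $\bZ/L$, put $c(O)=\sum_{y\in O}c(y)$. We claim that
\begin{equation}\label{classes}
c(O)\neq|O|\,c(0)\ \text{ for }O\neq\{0\},\qquad c(O)\neq-|O|\,c(0)\ \text{ for all }O.
\end{equation}
The chain $c(O)$ comes from a path with $|O|L$ steps, and the absolute values of the coefficients of $|O|c(0)$ add up to $|O|L$. So if $c(O)=\pm|O|c(0)$, every step of this path follows the loop, in the direction given by the sign. For the plus sign and $O\neq\{0\}$, the word $w$ then equals one of its nontrivial cyclic shifts, and is a proper power. For the minus sign, $w$ is conjugate to $w^{-1}$, which is impossible in a free group. This proves \eqref{classes}.

Let $P$ be the monomial representation on $k^{\bZ/L}$ with general weights $\omega$. By \eqref{holonomy}, the eigenvalues of $P(w)$ are the roots $\zeta$ of the equations $\zeta^{|O|}=\omega^{c(O)}$. Put $\lambda=\mu\,\omega^{-c(0)}$, which is a general element of $k^\times$. By Theorem \ref{borel}, there is a representation $S:F\to\SL_2$ such that $S(w)$ has eigenvalues $\lambda^{\pm1}$.

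Take $\alpha_0=P\otimes S$. The eigenvalues of $\alpha_0(w)$ are the products $\lambda^{\pm1}\zeta$, and
\[
(\lambda^{\pm1}\zeta)^{|O|}=\mu^{\pm|O|}\,\omega^{c(O)\mp|O|c(0)}.
\]
The choice of $O=\{0\}$ and the upper sign gives $\mu$. For every other choice, the right hand side is a nonconstant function of $\omega$, by \eqref{classes}. This gives (1) for general $\omega$.

The vector $f$ lies in $e_0\otimes k^2$. Hence $\alpha_0(g_i)^{-1}f$ is a nonzero vector in $e_{n_i}\otimes k^2$, and similarly for the covectors. So (2) follows from \eqref{distinct}.
\end{proof}

\begin{prop}\label{Qspan}
The operators $Q(\alpha,u,v)$, where $\alpha:F\to\GL_{2L}$ is nonresonant and $(u,v)$ is a coupling, span $\End(B_0)$.
\end{prop}

\begin{proof}
Let $\eta\in\End(B_0)$ satisfy $\Tr(Q\eta)=0$ for all these operators. This is an identity of regular functions, so it also holds over $k((z))$.

Fix an eigenvalue $\mu$ of $C$, and take $\alpha_0$ from Lemma \ref{test}. The nonresonant representations form an open subset of $\GL_{2L}^r$, which is nonempty by Theorem \ref{borel}. So there is a representation $\alpha$ over $k[[z]]$ that reduces to $\alpha_0$ and is nonresonant over $k((z))$. By Hensel's lemma, $D=\alpha(w)$ has an eigenvalue $t\in\mu+zk[[z]]$, with right and left eigenvectors $f$, $\varphi$ defined over $k[[z]]$ and satisfying $\varphi f=1$. Nonresonance gives $t\neq\mu$.

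Let $(u,v)$ be a coupling over $k[[z]]$. By Lemma \ref{test}(1), the part $(1-f\varphi)X$ of the solution of \eqref{sylvester} has entries in $k[[z]]$. The other part is given by $\varphi X=\varphi E'C(C-t)^{-1}$. Therefore
\begin{equation}\label{polar}
Q\,\equiv\, t\,(Ef)\,(\varphi E')\,C(C-t)^{-1}\pmod{\End(B_0)[[z]]}.
\end{equation}

Now
\[
Ef=\sum_{i=1}^L\eps_i\,\beta(g_i)\,u_{x_i}\bigl(\alpha(g_i)^{-1}f\bigr).
\]
By Lemma \ref{test}(2), the $L$ vectors $u_{x_i}(\alpha(g_i)^{-1}f)\in B^{x_i}[[z]]$ can be prescribed independently. So \eqref{span} shows that $Ef$ can be any vector of $B_0$. In the same way, $\varphi E'$ can be any covector on $B_0$.

It follows from \eqref{polar} that all entries of $(C-t)^{-1}\eta$ lie in $k[[z]]$. Thus the rational matrix function $s\mapsto(C-s)^{-1}\eta$ has no pole at $\mu$. As $\mu$ was arbitrary, it has no pole at all. Since it vanishes at infinity, $\eta=0$.
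\end{proof}

\subsection{Dominance}\label{sec_dominance}

\begin{lem}\label{fixedweights}
Let $N\geq8L^5-2$, and let $\tau$ be any weights on $\Theta$. As $\rho$ ranges over $\Sigma_\tau$, the characteristic polynomials of $\rho(w)'$ are dense among the monic polynomials with the same degree and constant term.
\end{lem}

\begin{proof}
The constant term is indeed fixed, since $\det\rho(w)'=\det C$. Put $M=N-d$. We must show that the characteristic polynomials fill a set of dimension $b+M-1$. By \eqref{size}, we have $M\geq2Lb^2+2$.

By Proposition \ref{Qspan}, there are $b^2$ triples $(\alpha,u,v)$ of dimension $2L$ whose operators $Q$ form a basis of $\End(B_0)$. Take their direct sum. Add one more nonresonant summand, of dimension $M-2Lb^2\geq2$ and with zero coupling, so that every generator has total determinant $1$. Such a summand exists: multiply the generators of a general special linear representation by suitable scalars, and use Theorem \ref{borel}. We obtain a nonresonant $\alpha^0:F\to\SL_M$ and maps $u^0$ such that
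\begin{equation}\label{onto}
v\mapsto Q(\alpha^0,u^0,v)\quad\text{maps onto }\End(B_0).
\end{equation}

Let $\Sigma'$ be the variety of triples $(\rho,h_1,h_2)$, where $\rho\in\Sigma_\tau$, and $h_1$, $h_2$ are coprime monic polynomials of degrees $b$, $M$ whose product is the characteristic polynomial of $\rho(w)'$. It is \'etale over $\Sigma_\tau$. Let $h_C$ be the characteristic polynomial of $C$. The points $\rho_{\alpha,u^0,0}$, for nonresonant $\alpha\in\SL_M^r$, lift to $\Sigma'$ by taking $h_1=h_C$. These lifts form an irreducible set $\Sigma_0$. Let $\sigma_0\in\Sigma_0$ be the point given by $\alpha^0$.

The kernel of $h_1(\rho(w)')$ is a vector bundle of rank $b$ on $\Sigma'$, whose fibre at $\sigma_0$ is $B_0$. Near $\sigma_0$, projection identifies it with $B_0$. Restricting $\rho(w)'$ to it gives a morphism $\kappa$ from a neighbourhood of $\sigma_0$ to $\End(B_0)$, and the characteristic polynomial of $\kappa$ is $h_1$.

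By \eqref{Qdef} and \eqref{onto}, the differential of $\kappa$ at $\sigma_0$ is surjective, so $\kappa$ is smooth there. The matrices with characteristic polynomial $h_C$ form a subset of pure codimension $b$ in $\End(B_0)$. Hence every component of $\{h_1=h_C\}$ through $\sigma_0$ has codimension $b$ in $\Sigma'$.

Choose such a component $\Sigma_1$ that contains $\Sigma_0$. On $\Sigma_0$, the polynomial $h_2$ is the characteristic polynomial of $\alpha(w)$. So $h_2(\Sigma_1)$ has dimension $M-1$, by Theorem \ref{borel}. A general point of $\Sigma_1$ lies on no other component of $\{h_1=h_C\}$. At such a point, the fibre of $(h_1,h_2)$ therefore has codimension $b+M-1$ in $\Sigma'$. It follows that the image of $(h_1,h_2)$ has dimension at least $b+M-1$. Multiplication of monic polynomials has finite fibres, so the same is true of the image of $h_1h_2$.
\end{proof}

\begin{prop}\label{dominance}
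Suppose that $G=\SL_N$ with $N\geq8L^5-2$, or that $G$ has type $B$, $C$ or $D$ and rank $\ell\geq8L^5$. Then the map $\Sigma_G\to T/W$, $\rho\mapsto\chi(\rho(w))$, is dominant.
\end{prop}

\begin{proof}
Let $G=\SL_N$. The chains $c(y)$ of the marked points are linearly independent, so the eigenvalues $\tau^{c(y)}$ in \eqref{splitting} can be prescribed arbitrarily in $k^\times$. For each choice, Lemma \ref{fixedweights} shows that the remaining eigenvalues are general, subject to the condition on the determinant. This proves the first case.

For the other types we use a hypersurface argument, as in \cite{Bor83}. With the notation of \eqref{levis}, the variety $\Sigma_G$ contains both $\Sigma_{\SL_n}$ and $\Sigma_{\SL_m}\times K^r$. By the first case and Theorem \ref{borel}, the closure of its image contains the images in $T/W$ of the maximal tori of $H'$ and $H''$. These are two distinct irreducible hypersurfaces. The closure is irreducible, so it is all of $T/W$.
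\end{proof}

\section{Irreducibility and equidistribution of word maps}

We now apply Proposition \ref{criterion} to $\Sigma_G$. It remains to compute the lattice $\cN$, which requires an extra step for symplectic groups.

\subsection{The lattice of valuations}

We keep the assumptions and notation of the previous section.

\begin{prop}\label{lattice}
If $G$ has rank $\ell\geq8L^5$, then $\cN=X_*(T)$.
\end{prop}

\begin{proof}
By Lemma \ref{monodromy} and Propositions \ref{scaling} and \ref{dominance}, the first assertion of Proposition \ref{criterion} applies. Thus $\nu\in\cN$. Choose $y=g_i^+$ with $i\in I$. The coefficient of $\delta_y$ in $\nu$ is $\pm1$, and that of $\delta_*$ is $0$. Subtracting from $\nu$ its image under the transposition of $y$ and $*$, we get $\delta_y-\delta_*\in\cN$.

In types $A$, $B$ and $D$, the $W$-orbit of this coroot generates the coroot lattice, which is $X_*(T)$. In type $C$, it generates the vectors with even coordinate sum in $X_*(T)=\bZ^\ell$. So it remains to find an element of $\cN$ with odd coordinate sum when $G=\Sp_{2\ell}$.

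Write the natural module as an orthogonal sum of symplectic planes $V_y$, each spanned by weight vectors of weights $\pm\theta_y$. Let $\rho\in\Sigma_G$. For an edge $(y,x)$ of $\Theta$, the operator $\rho(x)$ maps $V_y$ to $V_{xy}$ by a diagonal matrix. In particular, for $i\in I$, the operator $\rho(w)$ acts on $V_{g_i^+}$ by some matrix ${\rm diag}(m_i,m_i^{-1})$. Put $q_i=m_i^{\eps_i}$. By Proposition \ref{dominance}, we may choose $\rho$ so that $\rho(w)$ has $2\ell$ distinct eigenvalues, and so that the $q_i^2$ are distinct.

For $h\in\Sp(V_{1^+})=\SL_2$, let $\rho_h$ be obtained from $\rho$ by replacing $\rho(a)$ with $\rho(a)h$. By Lemma \ref{fox}, the operator $\rho_h(w)$ preserves each plane $V_{g_i^+}$, $i\in I$, and agrees with $\rho(w)$ on the orthogonal complement of their sum. Conjugation by a diagonal matrix does not change diagonal entries. Hence the trace of $\rho_h(w)$ on $V_{g_i^+}$ is $h_{11}q_i+h_{22}q_i^{-1}$.

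Fix $j\in I$ and $c\in\{0,1\}$. Choose $h\in\SL_2(k((z)))$ with
\[
h_{11}=1+q_j^{-1}z^{-1},\qquad h_{22}=1-c\,q_jz^{-1}.
\]
The traces become
\[
q_i+q_i^{-1}+z^{-1}\bigl(q_i/q_j-c\,q_j/q_i\bigr),\qquad i\in I.
\]
They are pairwise distinct, since their constant terms are. If $c=0$, each of them has a simple pole. If $c=1$, the trace with index $j$ is the same as for $\rho$, and each of the others has a simple pole.

An element of $\SL_2(k((z)))$ whose trace has a simple pole has eigenvalues in $k((z))$, of orders $1$ and $-1$. In both cases, therefore, $\rho_h(w)$ has $2\ell$ distinct eigenvalues in $k((z))$. So $\rho_h$ lifts to a point of $\tX_G(k((z)))$. The valuation of this point has $|I|-c$ coordinates equal to $\pm1$, and its other coordinates are zero. One of the two values of $c$ gives an odd coordinate sum.
\end{proof}

\subsection{Algebraic groups}

From now on, $w$ is any nontrivial word, and $L$ is the length of its cyclic reduction.

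\begin{thm}\label{main}
Suppose that $w$ is not a proper power. Let $G$ be a simply connected simple algebraic group over $k$ of rank at least $8L^5$. Then the generic fibre of $w:G^r\to G$ is geometrically irreducible.
\end{thm}

\begin{proof}
By Lemma \ref{reduction}, it suffices to treat the general fibre of $\tX_G\to T$. We may therefore assume that $w$ is cyclically reduced. If $L=1$, this fibre is $G/T\times G^{r-1}$. If $L\geq2$, then $G$ is of classical type, and $\tX_G$ is irreducible by Lemma \ref{monodromy}. Propositions \ref{scaling}, \ref{dominance} and \ref{lattice} verify the remaining hypotheses of Proposition \ref{criterion}.
\end{proof}

This gives a complete characterization in large rank:

\begin{cor}
Let $G$ be simply connected and simple of rank at least $8L^5$. The generic fibre of $w:G^r\to G$ is geometrically irreducible if and only if $w$ is not an $e$-th power for any $e>1$ that is invertible in $k$.
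\end{cor}

\begin{proof}
Write $w=w_0^e$, where $e\geq1$ and $w_0$ is not a proper power. Theorem \ref{main} applies to $w_0$. The $e$-th roots of a general element $t\in T$ lie in its centralizer $T$, and the fibres of $w_0$ over all of them are nonempty and irreducible. The fibre $w^{-1}(t)$ is the disjoint union of these fibres. There is exactly one root if and only if $k$ contains no nontrivial $e$-th root of unity.
\end{proof}

\subsection{Finite groups}

For a finite group $H$, put $P_w(g)=|w^{-1}(g)|/|H|^r$ for $g\in H$, and let
\[
\mathrm{dist}(w,H)=\sum_{g\in H}\bigl|P_w(g)-|H|^{-1}\bigr|.
\]
The passage from Theorem \ref{main} to finite groups is the Lang--Weil argument used in \cite{LST19}.

\begin{thm}\label{finite}
Suppose that $w$ is not a proper power, and let $\ell\geq8L^5$. Let $G$ be a simply connected absolutely simple group over $\bF_q$ of absolute rank $\ell$, and let $H$ be $G(\bF_q)$ or its quotient by the centre. Then
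\[
\mathrm{dist}(w,H)=O_{w,\ell}(q^{-1/2}).
\]
In particular, all but a proportion $O_{w,\ell}(q^{-1/2})$ of the elements of $H$ are values of $w$.
\end{thm}

\begin{proof}
The $L^1$-distance does not increase on passing to a quotient, so we take $H=G(\bF_q)$. Put $D=\dim G$, and let $\mathcal G$ be the simply connected Chevalley group scheme over $\bZ$ of the same absolute type.

Call a point of $\mathcal G$ good if the fibre of $w$ over it is geometrically irreducible of dimension $(r-1)D$. The good points form a constructible set \cite[9.2.6, 9.7.7]{EGA}. By Theorems \ref{borel} and \ref{main}, this set contains the generic point of every fibre of $\mathcal G\to{\rm Spec}\,\bZ$. In each characteristic, the other points thus lie in a closed subset of dimension less than $D$. By constructibility, its degree is bounded independently of the characteristic.

The group $G$ splits over an extension of $\bF_q$ of degree at most $2$. So $G$ and the fibres of $w$ have affine embeddings over $\bF_q$ with bounded ambient dimension and degree. It follows that all but $O(q^{D-1})$ elements of $H$ are good.

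By the Lang--Weil estimate \cite{LW54}, a geometrically irreducible variety of dimension $j$ over $\bF_q$ has $q^j(1+O(q^{-1/2}))$ rational points, with a constant depending only on its degree and ambient dimension. Hence $P_w(g)=|H|^{-1}(1+O(q^{-1/2}))$ uniformly for good $g$. The remaining elements then have total mass $O(q^{-1/2})$ for both distributions, and the result follows.
\end{proof}

\begin{cor}
Fix $\ell\geq8L^5$, and let $H$ range over the simple groups of Theorem \ref{finite}. Then $\mathrm{dist}(w,H)\to0$ as $|H|\to\infty$ if and only if $w$ is not a proper power.
\end{cor}

\begin{proof}
One direction is Theorem \ref{finite}. For the other, let $w$ be an $e$-th power with $e>1$. Take $G$ split and $q\equiv1\pmod e$, and let $Z$ be the centre of $G(\bF_q)$. Let $T$ be a split maximal torus.

If $t\in T^\circ(\bF_q)$ is congruent to $g^e$ modulo $Z$, then $g$ centralizes $t$. So $t$ lies in the subgroup $T(\bF_q)^eZ$. Since $Z$ is generated by two elements, this subgroup has index at least $e^{\ell-2}\geq2$ in $T(\bF_q)$. The conjugates of the regular elements outside it make up a proportion at least $1/(2|W|)-o(1)$ of $G(\bF_q)$. None of their images in $G(\bF_q)/Z$ is a value of $w$.
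\end{proof}

\begin{thebibliography}{BGK14}

\bibitem[BGK14]{BGK14} T.~Bandman, S.~Garion and B.~Kunyavski\u{\i}, \emph{Equations in simple matrix groups: algebra, geometry, arithmetic, dynamics}, Cent. Eur. J. Math. \textbf{12} (2014), 175--211.

\bibitem[BK13]{BK13} T.~Bandman and B.~Kunyavski\u{\i}, \emph{Criteria for equidistribution of solutions of word equations on ${\rm SL}(2)$}, J. Algebra \textbf{382} (2013), 282--302.

\bibitem[Bor83]{Bor83} A.~Borel, \emph{On free subgroups of semi-simple groups}, Enseign. Math. \textbf{29} (1983), 151--164.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES \textbf{24} (1965) and \textbf{28} (1966).

\bibitem[Fox53]{Fox53} R.~H.~Fox, \emph{Free differential calculus I}, Ann. of Math. \textbf{57} (1953), 547--560.

\bibitem[GS09]{GS09} S.~Garion and A.~Shalev, \emph{Commutator maps, measure preservation, and $T$-systems}, Trans. Amer. Math. Soc. \textbf{361} (2009), 4631--4651.

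\bibitem[Hal49]{Hal49} M.~Hall, \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. \textbf{67} (1949), 421--432.

\bibitem[LST19]{LST19} M.~Larsen, A.~Shalev and P.~H.~Tiep, \emph{The probabilistic Waring problem for finite simple groups}, Ann. of Math. \textbf{190} (2019), 561--608.

\bibitem[LW54]{LW54} S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem[Lyn50]{Lyn50} R.~C.~Lyndon, \emph{Cohomology theory of groups with a single defining relation}, Ann. of Math. \textbf{52} (1950), 650--665.

\bibitem[Sha13]{Sha13} A.~Shalev, \emph{Some results and problems in the theory of word maps}, in Erd\H{o}s Centennial, Bolyai Soc. Math. Stud. \textbf{25} (2013), 611--649.

\bibitem[Sta83]{Sta83} J.~R.~Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem[Ste65]{Ste65} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES \textbf{25} (1965), 49--80.

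\bibitem[Ste68]{Ste68} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem[Vol20]{Vol20} J.~Vol\v{c}i\v{c}, \emph{Free Bertini's theorem and applications}, Proc. Amer. Math. Soc. \textbf{148} (2020), 3661--3671.

\bibitem[Wei72]{Wei72} C.~M.~Weinbaum, \emph{On relators and diagrams for groups with one defining relation}, Illinois J. Math. \textbf{16} (1972), 308--322.

\end{thebibliography}

\end{document}
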